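\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\AQ}{\mathcal{A}_Q(\mathbb{R}^n)}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sharp excess estimates for stationary currents]{Sharp excess estimates for stationary integral currents and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Almgren's approximation theorem for integral currents that are only stationary, at every multiplicity $Q$, provided the dimension is at most three or the codimension is at most two. It follows from a reverse H\"older inequality for the tangent planes, valid for every exponent $p<2Q/(Q-1)$. This range is optimal, and we also obtain it for area-minimizing currents of arbitrary dimension and codimension. The main step is an optimal height bound. As further applications, we show that blow-ups of these currents converge strongly to Dir-stationary $Q$-valued functions, and we prove a Liouville-type theorem.
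\end{abstract}

\maketitle

\section{Introduction}

Almgren's regularity theory \cite{A} compares an area-minimizing current near a plane of multiplicity $Q$ with a Dir-minimizing $Q$-valued function. The comparison rests on his approximation theorem: if the excess $E$ is small, the current agrees with a Lipschitz $Q$-valued graph outside a set of mass $CE^{1+\gamma}$. Both his proof and the later one by De Lellis and Spadaro \cite{DS2} construct competitors. Dir-stationary $Q$-valued functions, that is, critical points of the Dirichlet energy for inner and outer variations, are studied in the hope that they play the same role for stationary currents \cite{HS,Lee}. The purpose of this paper is to establish this link.

We use the notation of \cite{DS} for $Q$-valued functions. Let $m\ge2$ and $n\ge1$. We write the points of $\R^{m+n}$ as $(x,y)$, and set $C_r(x)=B_r(x)\times\R^n$ and $\vec e=e_1\wedge\dots\wedge e_m$. The center is omitted when it is the origin.

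\begin{definition}
A stationary current of degree $Q$ in $C_r(x)$ is an integer rectifiable $m$-current $T$ of finite mass in $C_r(x)$ such that:

(1) $\partial T=0$ in $C_r(x)$, and the projection of $T$ to $\R^m$ is $Q[\![B_r(x)]\!]$;

(2) $\int\dv_TX\,d\|T\|=0$ for every $X\in C^1_c(C_r(x),\R^{m+n})$.

\noindent Its excess measure is
\[
\e_T(F)=\|T\|(F\times\R^n)-Q|F|=\frac12\int_{F\times\R^n}|\vec T-\vec e\,|^2\,d\|T\|.
\]
We call $T$ admissible if $m\le3$, or $n\le2$, or $T$ is area-minimizing.
\end{definition}

For the linear problem, Lin \cite{L} proved continuity in dimension two, and Hirsch and Spolaor \cite{HS} proved H\"older continuity there. In higher dimensions Lee obtained a logarithmic decay of the energy \cite{Lee}, and recently H\"older continuity \cite{Lee2}. For the nonlinear problem, the preprints \cite{O1,O2} bound the dimension of the singular set of a stationary integral varifold by $m-1$. They work with measure-valued blow-ups rather than with a superlinear approximation. The closest earlier result is in \cite{HS2}, where higher integrability and a superlinear approximation are proved for two-valued stationary Lipschitz graphs.

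The difficulty is that stationarity alone gives a Lipschitz approximation whose error is only linear in the excess; see \cite{A,BDD}. This cannot be improved by any power. A catenoid in $\R^{m+1}$ with a neck of size $t$ has tilt excess of order $t^m$, or $t^2\log\frac1t$ if $m=2$, while the neck has mass of order $t^m$. However, the two ends of a catenoid have opposite orientations, so its excess as a current is not small. Our main theorem shows that orientation can replace minimality.

\begin{theorem}\label{thm:Lp}
Let $Q\ge2$ and $2<p<\frac{2Q}{Q-1}$. Every admissible current $T$ of degree $Q$ in $C_4$ satisfies
\[
\int_{C_2}|\vec T-\vec e\,|^p\,d\|T\|\le C\Big(\int_{C_4}|\vec T-\vec e\,|^2\,d\|T\|\Big)^{p/2},
\]
where $C$ depends only on $m,n,Q,p$.
\end{theorem}

There is no assumption of graphicality or stability, and none on the singular set. The first application is the approximation theorem, with an explicit exponent.

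\begin{theorem}\label{thm:approx}
Let $Q\ge2$ and $1<s<\frac{Q}{Q-1}$. There is $C=C(m,n,Q,s)$ with the following property. Let $T$ be admissible of degree $Q$ in $C_4$, let $E=\e_T(B_4)$, and let $CE<\lambda<1$. Then there are $f:B_1\to\AQ$ with $\Lip f\le C\sqrt\lambda$ and a Borel set $K\subset B_1$ such that $T$ coincides with the graph of $f$ over $K$, and
\begin{align*}
|B_1\setminus K|+\|T\|\big((B_1\setminus K)\times\R^n\big)&\le C(E/\lambda)^s,\\
\Big|\e_T(B_r)-\frac12\int_{B_r}|Df|^2\Big|&\le C\lambda(E/\lambda)^s\qquad(0<r\le1).
\end{align*}
\end{theorem}

Taking for $\lambda$ a small power of $E$ gives Almgren's estimates. When $n\ge2$, Theorem \ref{thm:Lp} fails for $p=\frac{2Q}{Q-1}$ and Theorem \ref{thm:approx} fails for $s>\frac{Q}{Q-1}$. As far as we know, these exponents are new even for area-minimizing currents, for which \cite{A,DS2} give an unspecified gain. For two-dimensional Dir-minimizing functions, the threshold $\frac{2Q}{Q-1}$ is due to Spadaro \cite{Sp}.

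Both theorems rest on the following decay estimate and height bound.

\begin{theorem}\label{thm:decay}
There are $\alpha\in(0,1)$ and $C$, depending only on $m,n,Q$, with the following property. Let $T$ be admissible of degree $Q\ge1$ in $C_4$, and let $E=\e_T(B_4)$. If $x\in B_1$ and $CE^{1/(2-2\alpha)}<r\le\frac12$, then
\[
\e_T(B_r(x))\le CEr^{m-2+2\alpha}.
\]
Moreover, in $C_r(x)$ the current $T$ is a sum of admissible currents $T_j$ with positive degrees and disjoint supports, and $\spt T_j\subset\{|y-y_j|\le CE^{1/2}r^\alpha\}$ for some $y_j\in\R^n$.
\end{theorem}

For area-minimizing currents, height bounds of this type were proved by Krummel and Wickramasekera \cite{KW} and by De Lellis, Minter and Skorobogatova \cite{DMS}. Theorem \ref{thm:decay} gives a nonlinear version of the Liouville theorem of \cite{Lee}.

\begin{corollary}\label{cor:liouville}
Let $T$ be a current in $\R^{m+n}$ which is admissible of degree $Q\ge1$ in every $C_R$. Suppose that $\e_T(B_R)=o(R^m)$ and $\sup_{\spt T\cap C_R}|y|=o(R^\alpha)$ as $R\to\infty$. Then $T$ is a sum of $Q$ horizontal planes.
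\end{corollary}

It also allows us to identify Dir-stationary functions as the linearization of stationary currents, with no loss of energy. The height assumption below holds locally for each of the currents $T_j$ above, after a vertical translation.

\begin{theorem}\label{thm:blowup}
Let $B\subset\R^m$ be a ball and let $\varepsilon_k\downarrow0$. Let $T_k$ be admissible of degree $Q\ge1$ in $B\times\R^n$, with $\spt T_k\subset\{|y|\le M\varepsilon_k\}$ and $\e_{T_k}(B)\le M^2\varepsilon_k^2$. Then, along a subsequence, the sets $\{(x,y/\varepsilon_k):(x,y)\in\spt T_k\}$ converge locally in Hausdorff distance to the graph of a Dir-stationary function $u\in W^{1,2}\cap C^{0,\alpha}_{\rm loc}(B,\AQ)$, and
\[
\varepsilon_k^{-2}\e_{T_k}\rightharpoonup\tfrac12|Du|^2\,dx.
\]
\end{theorem}

The main idea is a sign. We use a version of Almgren's frequency relative to a plane, as in \cite{KW}, but with the excess in the numerator. Its derivative contains the difference between twice the excess and the tilt. An upper bound for this difference is a main tool of \cite{O1,O2}. We need a lower bound, and orientation provides one pointwise if $\min(m,n)\le2$, and after a correction if $m=3$. The frequency is then almost monotone as long as it is below one, which is enough to rule out thin necks between distant sheets. The pointwise inequality fails when $m\ge4$ and $n\ge3$. In that range we treat only area-minimizing currents, and the stationary case remains open. We do not use the results of \cite{Lee2,O1,O2}.

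The paper is organized as follows. Section 2 collects basic facts on stationary currents. In Section 3 we prove Theorem \ref{thm:decay} and Corollary \ref{cor:liouville}. In Section 4 we prove Theorem \ref{thm:blowup} and study the blow-ups. Theorems \ref{thm:Lp} and \ref{thm:approx} are proved in Section 5.

\section{Preliminaries}

Constants depend only on $m,n,Q$ unless we say otherwise, and $\omega_m=|B_1|$. We drop $T$ from the notation when possible, and set
\begin{gather*}
\cE(x,r)=r^{2-m}\e(B_r(x)),\qquad Y(x,r)=\{y:(x',y)\in\spt T\cap C_r(x)\},\\
h(x,r)=\operatorname{diam}Y(x,r).
\end{gather*}
We call $h(x,r)$ the height of $T$ over $B_r(x)$.

We recall two consequences of stationarity \cite{All,S}. The first is the mean value inequality: if $F\ge0$ is smooth and convex and $z\in\spt T$, then
\begin{equation}\label{eq:mean}
\omega_mr^mF(z)\le\int_{|z'-z|<r}F(z')\,d\|T\|(z')
\end{equation}
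whenever the ball lies in the domain. In particular $\spt T$ is bounded over compact subsets of the base, so test fields need compact support only in $x$. The second is the tilt inequality. Let $P$ be the orthogonal projection onto the tangent plane of $T$, and $P_\Pi$ the one onto the direction of an affine $m$-plane $\Pi$. For every cutoff function $\zeta(x)$,
\begin{equation}\label{eq:tilt}
\int\zeta^2|P-P_\Pi|^2\,d\|T\|\le C\int|D\zeta|^2\operatorname{dist}(\cdot,\Pi)^2\,d\|T\|.
\end{equation}

With respect to $\R^m\times\R^n$, write
\[
P=\begin{pmatrix}I-A&\Xi^t\\ \Xi&V\end{pmatrix},\qquad \tau=\tr A=\tr V,\qquad J=\vec T\cdot\vec e,\qquad g=|\vec T-\vec e\,|^2=2(1-J).
\]
Then $\Xi^t\Xi=A-A^2$, $\Xi\Xi^t=V-V^2$, $J^2=\det(I-A)$, and $A$ has rank at most $n$. For $X\in C^1_c(B_r(x),\R^m)$ we have $\int J\dv X\,d\|T\|=Q\int\dv X\,dx=0$. Subtracting this from the first variation along $(X(x),0)$ gives
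\begin{equation}\label{eq:inner}
\int\big(g\dv X-2A:DX\big)\,d\|T\|=0.
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $b=(\tau-g)_+$ if $m=3$ and $b=0$ otherwise, and let $\sigma=g-2b$.

(1) $\tau\le mg$ and $(\tau-g)_+\le C\tau^2$. Where $J\ge0$, also $|g-\tau|\le C\tau^2$.

(2) If $m\le3$ or $n\le2$, then $b=(\tau-g)_+$. In all cases $b\le A\nu\cdot\nu$ for every unit vector $\nu$.

(3) $|\Xi|^2\le m\sigma$. In particular $\sigma\ge0$.
\end{lemma}

\begin{proof}
Let $1\ge a_1\ge\dots\ge a_m\ge0$ be the eigenvalues of $A$. Since
\[
|J|\le\sqrt{(1-a_1)(1-a_2)}\le1-\tfrac12(a_1+a_2),
\]
we have $g\ge a_1+a_2$. Hence $\tau\le mg$ and $\tau-g\le\sum_{i\ge3}a_i$. This sum vanishes if $\min(m,n)\le2$, and it is the least eigenvalue if $m=3$. This proves (2). The rest of (1) follows from $2(1-|J|)=\tau+O(\tau^2)$.

If $b=0$, then (3) follows from $|\Xi|^2\le\tau\le mg$. If $b>0$, then $m=3$. Put $t=1-\tau/3$, so that $|J|\le t^{3/2}$. By concavity,
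\[
\sigma=3g-2\tau\ge6t(1-\sqrt t)\ge3t(1-t)\ge\sum_ia_i(1-a_i)=|\Xi|^2.\qedhere
\]
\end{proof}

Suppose that $Y(x,r)$ is covered by finitely many disjoint open sets $U_j$. We call the restrictions of $T$ to $B_r(x)\times U_j$ the corresponding \emph{pieces} of $T$. They are stationary in $C_r(x)$, and admissible if $T$ is. Their degrees and excess measures add up to those of $T$. We say that $T$ \emph{splits} over $B_r(x)$ if it is the sum there of at least two pieces, all of positive degree. In that case it also splits over every ball contained in $B_r(x)$.

\begin{lemma}\label{lem:pieces}
Let $T$ be stationary of degree $Q\ge1$ in $C_{2r}(x)$, with $\e(B_{2r}(x))<\omega_mr^m$. Suppose $Y(x,2r)$ is covered by $N$ sets of diameter at most $d$. Then over $B_r(x)$ the current $T$ is a sum of pieces of positive degree and height at most $Nd$. In particular, $T$ splits over $B_r(x)$ if $h(x,r)>Nd$.
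\end{lemma}

\begin{proof}
Take the closures of the $N$ sets and merge those that meet. We obtain disjoint compact sets of diameter at most $Nd$, and hence pieces over $B_{2r}(x)$. A piece of negative degree would have excess at least $|B_{2r}|$. By \eqref{eq:mean}, a piece of degree zero meeting $C_r(x)$ would have excess at least $\omega_mr^m$.
\end{proof}

\begin{lemma}\label{lem:soft}
There is $N=N(m,Q)$ such that for every $\kappa>0$ there is $\varepsilon>0$ with the following property. Let $T$ be stationary of degree $Q$ in $C_{4r}(x)$, with
\[
\e(B_{4r}(x))\le\tfrac12\omega_mr^m,\qquad\int_{C_{4r}(x)}\tau\,d\|T\|\le\varepsilon r^m.
\]
Then $Y(x,2r)$ is covered by $N$ sets of diameter at most $2\kappa r$, and $\e(B_r(x))\le\kappa r^m$.
\end{lemma}

\begin{proof}
Let $x=0$ and $r=1$, and consider a sequence $T_k$ with $\int\tau\,d\|T_k\|\to0$. Given $(x_k,y_k)\in\spt T_k\cap C_2$, translate this point to the origin. By Allard's compactness theorem \cite{All}, the varifolds subconverge in the unit ball to a stationary integral varifold with horizontal tangent planes and density at least one at the origin. The limit remains stationary when multiplied by a function of $y$. By the monotonicity formula it has mass at least $\omega_m$ in $\{|y|<\kappa/2\}$. Thus $\|T_k\|(\{|y-y_k|<\kappa/2\})\ge\omega_m/2$ for large $k$. So a $\kappa$-separated subset of $Y(0,2)$ has at most $N=2(4^mQ+1)$ points, which proves the first assertion.

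Over $B_2$, the current $T_k$ is therefore a sum of at most $N$ pieces whose heights tend to zero. After a vertical translation, each subconverges as a varifold to an integer multiple of $B_2\times\{0\}$, by the compactness and constancy theorems. So $\e_{T_k}$ subconverges in $B_2$ to an integer multiple of Lebesgue measure. The integer is zero because $0\le\e_{T_k}(B_2)\le\omega_m/2$.
\end{proof}

\begin{lemma}\label{lem:orient}
If $T$ is stationary of degree $Q$ in $C_{2r}(x)$ and $r^{-m}\e(B_{2r}(x))$ is sufficiently small, then
\[
\int_{C_r(x)}|g-\tau|\,d\|T\|\le C\int_{C_{2r}(x)}\tau^2\,d\|T\|,\qquad\e(B_r(x))\le C\int_{C_{2r}(x)}\tau\,d\|T\|.
\]
\end{lemma}

\begin{proof}
Let the ball be $B_1$. The second inequality follows from the first, and by Lemma \ref{lem:algebra} we only have to bound the mass of $\{J<0\}\cap C_1$. By the area formula, almost every point of this set lies over a point $x$ at which $\e$ has Lebesgue density at least one. For such $x$, let $t$ be the largest radius in $(0,1]$ with $\e(B_t(x))\ge c_0t^m$, where $c_0=4^{-m}\omega_m/2$. As the excess is small, $t<1/20$. Lemma \ref{lem:soft} with $\kappa=c_0/2$ gives $\int_{C_{4t}(x)}\tau\,d\|T\|\ge ct^m$. By the Cauchy--Schwarz inequality,
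\[
\int_{C_{4t}(x)}\tau^2\,d\|T\|\ge ct^m\ge c\,\e(B_{20t}(x)).
\]
Since $g\ge2$ on $\{J<0\}$, Vitali's covering lemma finishes the proof.
\end{proof}

Finally, we quote two results of \cite{DS2}. The first does not require minimality. The second is a direct consequence of Almgren's approximation theorem, and we use it only when $m\ge4$ and $n\ge3$.

\begin{proposition}[{\cite[Proposition 3.2 and Theorem 2.4]{DS2}}]\label{prop:DS}
Let $T$ be stationary of degree $Q\ge1$ in $C_4$, and let $E=\e(B_4)$.

(1) Suppose $CE<\lambda<1$, and let $K$ be the set of $x\in B_2$ such that $\e(B)\le\frac\lambda2|B|$ for every ball with $x\in B\subset B_4$. There is $f:B_2\to\AQ$ with $\Lip f\le C\sqrt\lambda$ whose graph coincides with $T$ over $K$.

(2) If $T$ is area-minimizing, then $\int_{C_1}\tau^2\,d\|T\|\le CE^{1+\gamma}$, where $\gamma=\gamma(m,n,Q)\in(0,\frac12]$.
\end{proposition}

No smallness is needed in (2), since the inequality is trivial when $E$ is bounded away from zero.

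\section{Excess decay estimate and its applications}

Let $T$ be admissible of degree $Q\ge1$. Fix a center $x_0$, and put $\rho=|x-x_0|$, $\nu=(x-x_0)/\rho$ and $a=A\nu\cdot\nu$. Let
\[
\phi(t)=(1-t^2)_+^3,\qquad\chi(t)=-\phi'(t)/t,\qquad\psi(t)=t^2\chi(t),
\]
always evaluated at $t=\rho/r$. In this section all integrals are taken with respect to $\|T\|$. Define
\[
\Theta(r)=r^{2-m}\!\int\phi\,\sigma,\qquad D(r)=r^{2-m}\!\int\phi\,\tau,\qquad H(r)=\min_{\bar y\in\R^n}r^{-m}\!\int\chi\,|y-\bar y|^2.
\]
These are $C^1$ functions of $r$, and a dot will denote $r\frac{d}{dr}$. We omit the center from the notation.

\begin{lemma}\label{lem:freq}
Suppose $C_{4r}(x_0)$ lies in the domain of $T$. Then
\begin{gather}
\Theta(r)+D(r)\le C\cE(r),\quad\cE(r)\le C\big(\Theta(2r)+D(2r)\big),\quad D(r)^2\le CH(r)\Theta(2r),\label{eq:comp}\\
h(r)^2\le CH(2r),\qquad\text{and}\qquad H(r)\le Ch(r)^2\ \text{ if }\ \cE(r)\le r^2.\label{eq:hH}
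\end{gather}
If $h(r)\le r$, then $|\dot H|\le C\cE(r)$, and for every $\kappa\in[0,1]$,
\begin{equation}\label{eq:main}
\dot\Theta-\kappa\dot H\ge2\kappa(\Theta-\kappa H)-C\kappa\frac{h(r)}r\cE(r)-W(r).
\end{equation}
Here $W=0$ if $m\le3$ or $n\le2$, and $W(r)=Cr^{-2\gamma}\cE(4r)^{1+\gamma}$ otherwise.
\end{lemma}

\begin{proof}
Let $\bar y$ be the minimizer in $H(r)$. It is a weighted mean of $y$, so $|y-\bar y|\le h(r)$ on $\spt T\cap C_r(x_0)$. The first variation along $(0,\phi\,(y-\bar y))$ gives
\begin{equation}\label{eq:outer}
D=r^{2-m}\int\frac\psi\rho\,(y-\bar y)\cdot\Xi\nu.
\end{equation}
With Lemma \ref{lem:algebra}(3), this implies the last inequality of \eqref{eq:comp}. The other two follow from $\sigma\le g\le\sigma+2\tau$ and $\tau\le mg$. The first inequality of \eqref{eq:hH} is a case of \eqref{eq:mean}, and the second is clear.

Now let $h(r)\le r$. The first variation along $(\chi|y-\bar y|^2(x-x_0),0)$ gives
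\[
\int|y-\bar y|^2\big(\chi(m-\tau)+t\chi'(1-a)\big)+2\int\chi\rho\,(y-\bar y)\cdot\Xi\nu=0.
\]
Since $\bar y$ is the minimizer, $\dot H=-r^{-m}\int(m\chi+t\chi')|y-\bar y|^2$. Hence, by \eqref{eq:outer},
\begin{equation}\label{eq:Hdot}
|\dot H-2D|\le C\,(h(r)/r)^2\,\cE(r).
\end{equation}
In particular $|\dot H|\le C\cE(r)$.

Taking $X=\phi\,(x-x_0)$ in \eqref{eq:inner}, we get $\int\psi g=\int(m\phi g-2\phi\tau+2\psi a)$. Since $\dot\phi=\psi$, and $b=0$ unless $m=3$, it follows that
\[
\dot\Theta=2r^{2-m}\int\phi\,(g-\tau+b)+2R,\qquad\text{where }R=r^{2-m}\int\psi\,(a-b).
\]
Set $G=r^{2-m}\int\phi\,(g-\tau)_+$. By Lemma \ref{lem:algebra}(2), or by Lemma \ref{lem:algebra}(1) and Proposition \ref{prop:DS}(2) in the remaining case,
\[
\dot\Theta\ge2G+2R-W.
\]
Also $G\ge0$ and $\Theta\le D+G$. Finally, $a\ge b$ and $|\Xi\nu|\le\sqrt a\le\sqrt{a-b}+C\tau$. So \eqref{eq:outer} and Young's inequality give
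\[
2\kappa D\le R+\kappa^2H+C\kappa\frac{h(r)}r\cE(r).
\]
Together with \eqref{eq:Hdot}, these inequalities show that, up to the error terms in \eqref{eq:main},
\[
\dot\Theta-\kappa\dot H\ge2G+2\kappa D-2\kappa^2H\ge2\kappa(\Theta-\kappa H).\qedhere
\]
\end{proof}

The next proposition is the central step of the paper.

\begin{proposition}[Height bound]\label{prop:height}
There are $\varepsilon>0$ and $C$ with the following property. If $T$ is admissible of degree $Q\ge1$ in $C_{4r}(x)$ and $\cE(x,4r)\le\varepsilon r^2$, then over $B_r(x)$ it is a sum of pieces of positive degree and height at most $C\cE(x,4r)^{1/2}$.
\end{proposition}

\begin{proof}
We argue by induction, assuming the proposition for all degrees $1\le Q'<Q$. For $Q=1$ this assumption is empty. Let $L=2^{12}$.

\emph{Step 1: reduction.} We claim that there are $\varepsilon_1>0$ and $\Lambda$ such that, if $T$ is admissible of degree $Q$ in $C_L$ and
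\begin{equation}\label{eq:claim}
E:=\e(B_L)\le\varepsilon_1,\qquad h(0,L)\le\varepsilon_1,\qquad h(0,1)>\Lambda\sqrt E,
\end{equation}
then $T$ splits over $B_1$.

Assume the claim, and let $T$ have small excess $E'$ in $C_{4L}$. By Lemmas \ref{lem:soft} and \ref{lem:pieces}, either $T$ splits over $B_L$ or $h(0,L)\le\varepsilon_1$. So either $T$ splits over $B_1$, and the induction hypothesis applies to its pieces, or $h(0,1)\le\Lambda\sqrt{E'}$. In both cases $Y(0,\frac14)$ is covered by $Q$ sets of diameter at most $C\sqrt{E'}$. In the setting of the proposition, we rescale this statement and cover $B_{2r}(x)$ by a bounded number of small balls. Lemma \ref{lem:pieces} then gives the conclusion.

To prove the claim we choose, in this order, a small $\delta$, a small $\eta$, and then $\Lambda$ and $\varepsilon_1$. The constants $c,C$ below do not depend on these parameters.

\emph{Step 2: a small frequency stays small.} Assume \eqref{eq:claim} and fix a center $x\in B_4$. Consider the conditions
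\begin{equation}\label{eq:three}
\Theta(r)\le\eta H(r),\qquad|\dot H(r)|\le H(r),\qquad H(r)\le\delta^2r^2.
\end{equation}
For $16\le r\le512$ we have $B_1\subset B_{r/2}(x)$. Lemma \ref{lem:freq} gives
\[
c\,h(0,1)^2\le H(r)\le C\varepsilon_1^2,\qquad\Theta(r)+|\dot H(r)|\le CE.
\]
So for large $\Lambda$ and small $\varepsilon_1$, the conditions \eqref{eq:three} hold on $[16,512]$ even with their right-hand sides halved.

Let $r_x<16$ be the infimum of the radii $r$ such that \eqref{eq:three} holds on $[r,512]$. The second condition gives $H(r)\ge rH(16)/16$ for $r_x<r\le16$. The third then gives
\begin{equation}\label{eq:positive}
r_x\ge c\,h(0,1)^2>0.
\end{equation}

Let $r_x\le r\le16$. The values of $H$ on $[r,32r]$ are comparable. Hence \eqref{eq:comp} and \eqref{eq:hH} give
\begin{equation}\label{eq:small}
\cE(8r)\le C\sqrt\eta\,H(r),\qquad h(r)\le C\sqrt{H(r)}\le r.
\end{equation}
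If $W\ne0$, then $m\ge4$ and $\sigma=g$, so that $\cE(4r)\le C\Theta(8r)\le C\eta H(r)$. Let $I=\Theta/H$, and apply \eqref{eq:main} at the radius $r$ with $\kappa=I(r)$. The first term on the right vanishes. Using $\gamma\le\frac12$ and $H(r)\le(r/r_x)H(r_x)$, we obtain
\[
\dot I(r)\ge-C\eta\Big(\frac{H(r)}{r^2}\Big)^\gamma\ge-C\eta\,\delta^{2\gamma}\Big(\frac{r_x}r\Big)^\gamma.
\]
Integration against $dr/r$ gives $I(r_x)\le\frac12\eta+C\eta\delta^{2\gamma}\le\frac34\eta$ for small $\delta$. For small $\eta$, \eqref{eq:small} also gives $|\dot H(r_x)|\le\frac12H(r_x)$. So the first two inequalities of \eqref{eq:three} are strict at $r_x$, and therefore $H(r_x)=\delta^2r_x^2$. By \eqref{eq:hH} and \eqref{eq:small}, we conclude that
\begin{equation}\label{eq:output}
h(x,r_x)\ge c\delta r_x,\qquad\cE(x,8r)\le C\sqrt\eta\,\min\{h(x,r)^2,r^2\}\quad(r_x\le r\le16).
\end{equation}

\emph{Step 3: splitting.} For small $\eta$, the following statements hold for every $x\in B_4$.

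(a) \emph{$T$ splits over $B_{r_x}(x)$.} Indeed, by \eqref{eq:output} we may apply Lemma \ref{lem:soft} with a $\kappa$ such that $2N\kappa<c\delta$. We then apply Lemma \ref{lem:pieces}.

(b) \emph{If $r_x\le r\le1$ and $T$ splits over $B_{r/2}(x')$ for every $x'\in B_{2r}(x)$, then $T$ splits over $B_r(x)$.} Indeed, by \eqref{eq:output} the induction hypothesis applies to the pieces over $B_{r/2}(x')$. So $Y(x',r/8)$ is covered by $Q$ sets of diameter at most $C\eta^{1/4}h(x,r)$. Hence $Y(x,2r)$ is covered by a bounded number of such sets, and Lemma \ref{lem:pieces} applies.

Suppose that $T$ does not split over $B_1$, and put $x_0=0$. If $T$ does not split over $B_{2^{-k}}(x_k)$, then $2^{-k}>r_{x_k}$ by (a). By (b) there is $x_{k+1}$ with $|x_{k+1}-x_k|<2^{1-k}$ such that $T$ does not split over $B_{2^{-k-1}}(x_{k+1})$. All these points lie in $B_4$, so the construction never stops. This contradicts \eqref{eq:positive}.
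\end{proof}

In \cite{Lee}, the scaled energy of a Dir-stationary function is shown to decay at a rate controlled by its supremum. The height bound lets us run the same argument with the supremum replaced by the excess itself. The resulting estimate can be iterated.

\begin{proposition}\label{prop:decay}
There are $\theta\in(0,\frac12)$ and $\varepsilon>0$ such that, if $T$ is admissible of degree $Q\ge1$ in $C_r(x)$ and $\cE(x,r)\le\varepsilon r^2$, then $\cE(x,\theta r)\le\frac12\cE(x,r)$.
\end{proposition}

\begin{proof}
Let the ball be $B_1$, and let $E=\e(B_1)$. We work with one of the pieces over $B_{1/4}$ given by Proposition \ref{prop:height}. Let $\theta<2^{-7}$ and $E\le\theta^m$ be small. For $\theta\le r\le\frac1{32}$ we have $H(r)\le CE$, and \eqref{eq:main} gives
\[
r\frac d{dr}\Big(r^{-2\kappa}(\Theta-\kappa H)\Big)\ge-C_\theta E^{1+\gamma}.
\]
Hence $\Theta(r)\le C(\kappa+r^{2\kappa})E+C_\theta E^{1+\gamma}$. Given $\eta\in(0,1)$, choose $\kappa$, then $\theta$, then $\varepsilon$, so that $\Theta\le\eta E$ on $[\theta,4\theta]$. By \eqref{eq:comp}, $\cE(\theta)\le C\sqrt\eta\,E$. We sum over the pieces and take $\eta$ small.
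\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Define $\alpha$ by $\theta^{2\alpha}=\frac12$. Starting from $B_2(x)$, we can apply Proposition \ref{prop:decay} at the radii $r=2\theta^k$ as long as $CEr^{2\alpha}\le\varepsilon r^2$. This gives $\cE(x,r)\le CEr^{2\alpha}$ for $CE^{1/(2-2\alpha)}<r\le2$. After increasing the constant in the lower bound for $r$, Proposition \ref{prop:height} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
By Lemma \ref{lem:orient} and \eqref{eq:tilt}, $E_R:=R^{-m}\e(B_{4R})=o(R^{2\alpha-2})$. Fix $r>0$. For large $R$, Theorem \ref{thm:decay} applies at the radius $r/R$ to the current rescaled by $1/R$. It gives
\[
\e(B_r)\le Cr^{m-2+2\alpha}R^{2-2\alpha}E_R\to0.
\]
So $\e=0$, and the pieces in Proposition \ref{prop:height} have height zero. By the constancy theorem they are horizontal planes with multiplicity.
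\end{proof}

\section{The connection to Dir-stationary $Q$-valued functions}

We prove Theorem \ref{thm:blowup} in the following more precise form.

\begin{theorem}\label{thm:blowup2}
Theorem \ref{thm:blowup} holds, with local H\"older bounds for $u$ that depend only on $m,n,Q,M,B$. Moreover, for every compact $F\subset B$,
\begin{equation}\label{eq:quartic}
\int_{F\times\R^n}g^2\,d\|T_k\|=o(\varepsilon_k^2).
\end{equation}
If $\Phi(x,y,\xi)$ is continuous, has compact support in $x$, and satisfies $|\Phi|\le C(1+|\xi|^2)$, then
\begin{equation}\label{eq:strong}
\int\Phi\Big(x,\frac y{\varepsilon_k},\frac\Xi{\varepsilon_k}\Big)\,d\|T_k\|\to\int\sum_i\Phi(x,u_i,Du_i)\,dx.
\end{equation}
\end{theorem}

\begin{proof}
The statement is local, so we take $B=B_4$ and work over $B_1$. We pass to subsequences freely, and constants may depend on $M$.

\emph{Step 1: the limit.} Let $f_k$ and $K_k$ be given by Proposition \ref{prop:DS}(1) with $\lambda=\frac12$. After a truncation, the values of $f_k$ lie in $\{|y|\le M\varepsilon_k\}$. The maximal inequality gives $|B_2\setminus K_k|\le C\varepsilon_k^2$, and so $\int_{B_2}|Df_k|^2\le C\varepsilon_k^2$. Hence $f_k/\varepsilon_k$ converges in $L^2$ to some $u\in W^{1,2}$, and \eqref{eq:strong} holds when $\Phi$ does not depend on $\xi$.

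Fix $x\in B_1$ and $r\le\frac12$. For large $k$, Theorem \ref{thm:decay} gives pieces of $T_k$ over $B_r(x)$, of degrees $Q_j\ge1$, lying within $C\varepsilon_kr^\alpha$ of heights $y_j$. Then $\cG(f_k,\sum_jQ_j[\![y_j]\!])\le C\varepsilon_kr^\alpha$ almost everywhere in $K_k\cap B_r(x)$. This gives both the H\"older bound and the convergence of the supports.

\emph{Step 2: no singular part.} Let $\mu$ and $\beta$ be the weak limits of the projections to $\R^m$ of $\varepsilon_k^{-2}\tau\|T_k\|$ and $\varepsilon_k^{-1}\sqrt\tau\,\|T_k\|$. Write $\mu=\mu^a+\mu^s$ for the Lebesgue decomposition. By the Cauchy--Schwarz inequality, $\beta(F)^2\le Q|F|\mu(F)$ for every Borel set $F$. So $\beta$ is absolutely continuous, and $\beta(F)^2\le Q|F|\mu^a(F)$.

Apply \eqref{eq:outer} to the pieces over $B_{2r}(x)$ given by Proposition \ref{prop:height}. We get
\[
\int_{C_r(x)}\tau\,d\|T_k\|\le\frac Cr\,\cE(x,8r)^{1/2}\int_{C_{2r}(x)}\sqrt\tau\,d\|T_k\|.
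\]
Using Lemma \ref{lem:orient} and passing to the limit,
\begin{equation}\label{eq:RH}
\mu(B_r(x))^2\le C\mu(B_{17r}(x))\,\mu^a(B_{2r}(x)).
\end{equation}
At $\mu^s$-almost every $x$ we have $r^{-m}\mu(B_r(x))\to\infty$ and $\mu^a(B_r(x))=o(\mu(B_r(x)))$. The first property implies that $\mu(B_{17r}(x))\le17^m\mu(B_r(x))$ along some sequence $r\to0$. The second then contradicts \eqref{eq:RH}. So $\mu^s=0$.

\emph{Step 3: no oscillation and no concentration.} Let $x_0$ be a point of approximate differentiability of $u$ \cite[Corollary 2.7]{DS}. Write $u(x_0)=\sum_jQ_j[\![p_j]\!]$ with distinct $p_j$. The first order approximation has the form $\ell=\sum_jQ_j[\![\ell_j]\!]$, with $\ell_j(x)=p_j+L_j(x-x_0)$. For almost every $x_0$,
\[
\int_{B_{2r}(x_0)}\cG(u,\ell)^2=o(r^{m+2}).
\]
Indeed, the composition of $u$ with Almgren's embedding is $L^2$-differentiable almost everywhere. So the functions $r^{-2}\cG(u(x_0+r\,\cdot),u(x_0))^2$ are uniformly integrable on $B_2$ as $r\to0$.

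For small $r$ and large $k$, Step 1 shows that over $B_{2r}(x_0)$ the current $T_k$ is a sum of pieces $T_k^j$, one for each $p_j$. Let $\Pi_{j,k}$ be the graph of $\varepsilon_k\ell_j$. By \eqref{eq:tilt},
\begin{equation}\label{eq:cacc}
\limsup_{k\to\infty}\,\varepsilon_k^{-2}\sum_j\int_{C_r(x_0)}|P-P_{\Pi_{j,k}}|^2\,d\|T_k^j\|=o(r^m).
\end{equation}

For $l\in\mathbb N$, define $\mu_l$ in the same way as $\mu$, but after restricting to $\{\tau>l\varepsilon_k^2\}$. Let $\mu_\infty\le\mu$ be the decreasing limit of the $\mu_l$. If $l$ is large in terms of the $L_j$, then $\tau\le C|P-P_{\Pi_{j,k}}|^2$ on this set. So $\mu_\infty(B_r(x_0))=o(r^m)$ for almost every $x_0$, and Step 2 gives $\mu_\infty=0$. Thus the functions $\tau/\varepsilon_k^2$ are locally uniformly integrable with respect to $\|T_k\|$. By Lemma \ref{lem:orient},
\begin{equation}\label{eq:errors}
\int_{F\times\R^n}\big(\tau^2+|g-\tau|\big)\,d\|T_k\|=o(\varepsilon_k^2)
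\end{equation}
for compact $F$. This implies \eqref{eq:quartic}.

The images of $\|T_k\|$ under $(x,y/\varepsilon_k,\Xi/\varepsilon_k)$ converge to a measure $dx\otimes\lambda_x$, and the $y$-marginal of $\lambda_x$ is $u(x)$. If $x_0$ is also a Lebesgue point of $x\mapsto\lambda_x$, then \eqref{eq:cacc} shows that $\lambda_{x_0}$ is supported on the points $(p_j,L_j)$. Hence $\lambda_x=\sum_i\delta_{(u_i(x),Du_i(x))}$ almost everywhere. Since $|\Xi|^2\le\tau$, uniform integrability gives \eqref{eq:strong}.

\emph{Step 4: the equations.} We have $A=\Xi^t\Xi+O(\tau^2)$ and $V=\Xi\Xi^t+O(\tau^2)$. So \eqref{eq:strong} and \eqref{eq:errors} give $\varepsilon_k^{-2}\e_{T_k}\rightharpoonup\frac12|Du|^2dx$. Dividing \eqref{eq:inner} by $\varepsilon_k^2$, we obtain in the limit the inner variation formula
\[
\int\Big(|Du|^2\dv X-2\sum_iDu_i^tDu_i:DX\Big)dx=0.
\]
The first variation along $(0,\varepsilon_k\Psi(x,y/\varepsilon_k))$ reads $\int(\varepsilon_kD_x\Psi:\Xi+D_y\Psi:V)\,d\|T_k\|=0$. In the same way it yields the outer variation formula
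\[
\int\sum_i\Big(D_x\Psi(x,u_i):Du_i+D_y\Psi(x,u_i):Du_iDu_i^t\Big)dx=0.\qedhere
\]
\end{proof}

We call $u$ a \emph{blow-up} if, on every ball compactly contained in its domain, it is a limit as in Theorem \ref{thm:blowup2}. This class is invariant under translations and dilations of the domain and of the target. It is also compact in the following sense. Let $u_l$ be blow-ups whose suprema and energies are locally uniformly bounded. They are locally equicontinuous by Theorem \ref{thm:blowup2}. Applying that theorem to a diagonal sequence of currents, we see that a subsequence converges to a blow-up, locally uniformly and with convergence of the energy measures.

Let $\bar u=\frac1Q\sum_iu_i$, which is harmonic, and let $Z(u)=\{u=Q[\![\bar u]\!]\}$. If $u$ is not constant and $x\in Z(u)$, Almgren's frequency
\[
I(x,r)=\frac{r\int_{B_r(x)}|Du|^2}{\int_{\partial B_r(x)}\cG(u,u(x))^2}
\]
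is well defined and nondecreasing. Let $I(x)$ be its limit as $r\to0$. Then, for small $r$,
\begin{equation}\label{eq:order}
\int_{B_r(x)}|Du|^2\le C_x\,r^{m-2+2I(x)}.
\end{equation}
The normalized rescalings of $u-\bar u(x)$ at $x$ subconverge to nonzero blow-ups that are homogeneous of degree $I(x)>0$, the tangent functions. These facts are proved in \cite[Sections 3.4 and 3.5]{DS}. The proofs there use only the two variation formulas and the compactness just described.

\begin{lemma}\label{lem:strata}
Let $u$ be a nonconstant blow-up and let $Q\ge2$. Then
\[
\dim_{\mathcal H}\{x\in Z(u):I(x)<1\}\le m-2,\qquad\dim_{\mathcal H}\{x\in Z(u):I(x)<1/Q\}\le m-3.
\]
The second set is empty if $m=2$ or $Q=2$.
\end{lemma}

\begin{proof}
Let $v$ be a nonzero blow-up on $\R^m$, homogeneous of degree $d\in(0,1)$. Its average is harmonic and therefore zero, so $Z(v)$ is the zero set of $v$. At each zero $z$ the frequency is at most $\lim_{r\to\infty}I(z,r)=d$. A tangent function at $z$ is invariant along $z$ and along every direction in which $v$ is invariant.

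We use Federer's dimension reduction, as in \cite[Section 3.6]{DS}. Let $d_0\le1$, and suppose $\{I<d_0\}\subset Z(u)$ has positive $\mathcal H^t$ measure. Blowing up at a point of positive upper $\mathcal H^t_\infty$-density, we find a function $v$ as above with $d<d_0$ and $\mathcal H^t(Z(v))>0$. Repeating this at points outside the subspace of invariance, we may assume that $v$ is invariant along a subspace of dimension at least $t$. It therefore suffices to show that $v$ cannot depend on only one variable, and that $d\ge1/Q$ if it depends on two.

In one variable, the inner variation formula shows that $|Dv|$ is constant. This is impossible for $d<1$.

In two variables, write $v=r^dw(\vartheta)$. The outer variation formula gives $\int|w'|^2=d^2\int|w|^2$. By \cite[Proposition 1.5]{DS}, $w$ can be unrolled into closed curves $w_l\in W^{1,2}(\R/2\pi q_l\mathbb Z,\R^n)$ with $\sum_lq_l=Q$. Choose such a decomposition with the fewest curves. Two different curves then never take the same value over the same angle, since otherwise they could be joined. So the part of $v$ coming from $w_l$ satisfies the outer variation formula by itself in $\R^2\setminus\{0\}$. The sum of its sheets is harmonic there and homogeneous of degree $d\in(0,1)$, so it vanishes. Thus $w_l$ has mean zero, and Wirtinger's inequality gives $\int|w_l'|^2\ge Q^{-2}\int|w_l|^2$. Hence $d\ge1/Q$.

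For $Q=2$ we use an argument from \cite{SW}. Suppose there is a function $v$ with $d<\frac12$, and choose one that depends on the least number $k$ of variables. Then $k\ge3$, and $v$ has no zero in $\R^k\setminus\{0\}$. This set is simply connected, so $v$ consists there of two single-valued harmonic sheets. They are homogeneous of degree $d\in(0,1)$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $u$ be a blow-up on $B_2$, and let $1<s<\frac Q{Q-1}$, with no upper bound if $Q=1$. Put
\[
\omega(x,r)=r^{-m}\int_{B_{20r}(x)}\sum_i|Du_i-D\bar u(x)|^2.
\]
For every $\delta>0$, the set $Z=Z(u)\cap\overline B_1$ can be covered by finitely many balls $B_{r_j}(x_j)$, with $x_j\in Z$ and $r_j<\frac1{40}$, such that
\[
\sum_jr_j^m\le C(m),\qquad\sum_jr_j^m\,\omega(x_j,r_j)^s\le\delta.
\]
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of $x\in Z$ at which $\omega(x,r)\to0$. By Vitali's covering lemma, $Z_0$ has a countable cover satisfying both inequalities with $\delta/2$ in place of $\delta$. If $Q=1$ or $u$ is constant, then $Z=Z_0$. In general $Du_i=D\bar u$ almost everywhere on $Z$, so $|Z\setminus Z_0|=0$.

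Divide $Z\setminus Z_0$ into the three sets on which $I\ge1$, $1/Q\le I<1$ and $I<1/Q$. Put $d=1$, $d=1/Q$ and $d=0$, respectively. On each set, \eqref{eq:order} gives
\[
r^m\omega(x,r)^s\le C_x\,r^t,\qquad t=m-2s(1-d).
\]
Each set is empty or has zero $\mathcal H^t$ measure. For the first, $t=m$. For the second, $t>m-2$. The third is empty unless $m,Q\ge3$, and then $2s<3$ and $t>m-3$. In the last two cases we use Lemma \ref{lem:strata}.

Decompose each set into countably many parts on which $C_x$ is bounded. We can then cover $Z\setminus Z_0$ by balls for which both sums are as small as we wish. As $Z$ is compact, finitely many balls suffice.
\end{proof}

\section{Sharp integrability and the approximation theorem}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Let $s=p/2$. For an admissible current $T$ of degree $Q$ in $C_8$, put
\[
S(T)=\int_{C_1}g^s\,d\|T\|,\qquad E(T)=\e_T(B_8).
\]
By scaling and covering, it suffices to prove $S(T)\le CE(T)^s$. Constants may now depend on $s$. Since $g\le4$, we always have $S(T)\le CE(T)$. We include the case $Q=1$, and assume by induction that the estimate holds, with the same $s$, for all degrees $1\le Q'<Q$.

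\emph{Step 1: one subdivision.} We claim that there is $C_0\ge1$ such that, for every $\delta>0$, there is $C_\delta$ with the following property. For every $T$ as above there is a finite, possibly empty, family of weights $w_j>0$ and admissible currents $T_j$ of degree $Q$ in $C_8$ such that
\begin{equation}\label{eq:step}
\begin{gathered}
\sum_jw_j\le C_0,\qquad\sum_jw_jE(T_j)^s\le\delta E(T)^s,\\
S(T)\le C_0\sum_jw_jS(T_j)+C_\delta E(T)^s.
\end{gathered}
\end{equation}

Fix $\delta$, and suppose that for each $k$ a current $T_k$ violates the claim with $C_\delta=k$. Testing with the empty family gives $kE(T_k)^s<S(T_k)\le CE(T_k)$. So $\varepsilon_k=E(T_k)^{1/2}$ is positive and tends to zero. By the induction hypothesis, $T_k$ does not split over $B_2$ for large $k$. By Proposition \ref{prop:height}, its height over $B_2$ is then at most $C\varepsilon_k$. We restrict $T_k$ to $C_2$ and translate it vertically. By Theorem \ref{thm:blowup2}, a subsequence converges to a blow-up $u$ on $B_2$.

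Take the balls $B_{r_j}(x_j)$ of Lemma \ref{lem:cover}, with a small $\delta'$ in place of $\delta$. At each point of the compact set $F=\overline B_1\setminus\bigcup_jB_{r_j}(x_j)$, the function $u$ has at least two distinct values. By the convergence of the supports and \eqref{eq:strong}, $T_k$ splits over a fixed ball around such a point for all large $k$. The induction hypothesis and a finite cover give
\begin{equation}\label{eq:away}
\int_{F\times\R^n}g^s\,d\|T_k\|\le C'\varepsilon_k^{2s},
\end{equation}
where $C'$ denotes a constant independent of $k$.

Let $\Pi_{j,k}$ be the oriented tangent plane to the graph of $\varepsilon_k\bar u$ at $z_{j,k}=(x_j,\varepsilon_k\bar u(x_j))$. Let $C_r^{j,k}$ be the cylinder over the disk of radius $r$ about $z_{j,k}$ in this plane. The height of $T_k$ and the slope of the plane tend to zero. So for large $k$,
\[
\spt T_k\cap C_{r_j}(x_j)\subset C^{j,k}_{2r_j},\qquad\spt T_k\cap C^{j,k}_{16r_j}\subset C_{17r_j}(x_j).
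\]
Restrict $T_k$ to $C^{j,k}_{16r_j}$, and map this cylinder to $C_8$ by a rigid motion and a dilation. The resulting current $T_{j,k}$ is admissible. Its mass tends to $Q|B_8|$ and its excess tends to zero, so its degree is $Q$ for large $k$.

A Taylor expansion at $\vec e$ gives
\[
|\vec T_k-\vec\Pi_{j,k}|^2\le C|\Xi-\varepsilon_kD\bar u(x_j)|^2+Cg^2+C'\varepsilon_k^4.
\]
By \eqref{eq:quartic} and \eqref{eq:strong}, $\limsup_k\varepsilon_k^{-2}E(T_{j,k})\le C\omega(x_j,r_j)$. So the first two inequalities of \eqref{eq:step} hold for large $k$ with $w_j=(2r_j)^m$, if $\delta'$ is small. Moreover, $g^s\le C|\vec T_k-\vec\Pi_{j,k}|^{2s}+C'\varepsilon_k^{2s}$, and hence
\[
\int_{C_{r_j}(x_j)}g^s\,d\|T_k\|\le Cw_jS(T_{j,k})+C'\varepsilon_k^{2s}.
\]
We sum over $j$ and add \eqref{eq:away}. This gives the third inequality of \eqref{eq:step}, with $C_0$ independent of $\delta$ and with a last constant independent of $k$. This contradiction proves the claim.

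\emph{Step 2: iteration.} Choose $\delta$ with $C_0^2\delta^{1/s}\le\frac12$. After $l$ applications of \eqref{eq:step}, we have weights and currents with $\sum_jw_j\le C_0^l$ and $\sum_jw_jE(T_j)^s\le\delta^lE(T)^s$, and
\[
S(T)\le C_0^l\sum_jw_jS(T_j)+C_\delta E(T)^s\sum_{i<l}(C_0\delta)^i.
\]
By $S(T_j)\le CE(T_j)$ and H\"older's inequality, the first term is at most $C(C_0^2\delta^{1/s})^lE(T)$. Letting $l\to\infty$, we obtain $S(T)\le2C_\delta E(T)^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Take $f$ and $K$ from Proposition \ref{prop:DS}(1), restricted to $B_1$. Let $\e_\lambda(F)$ be the integral of $g$ over the part of $F\times\R^n$ where $g>\lambda/(4Q)$. By Theorem \ref{thm:Lp},
\[
\e_\lambda(B_2)\le C\lambda^{1-s}E^s.
\]
Since $2\e(F)\le\frac\lambda{4Q}\big(Q|F|+\e(F)\big)+\e_\lambda(F)$, every Borel set $F$ satisfies
\begin{equation}\label{eq:trunc}
\e(F)\le\tfrac\lambda4|F|+\e_\lambda(F).
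\end{equation}
Each point of $B_1\setminus K$ lies in a ball $B$ with $\e(B)>\frac\lambda2|B|$. This ball is contained in $B_2$ because $\lambda>CE$, and $\e_\lambda(B)\ge\frac\lambda4|B|$ by \eqref{eq:trunc}. Vitali's covering lemma and \eqref{eq:trunc} now give
\[
|B_1\setminus K|\le C(E/\lambda)^s,\qquad\e(B_1\setminus K)+\int_{B_1\setminus K}|Df|^2\le C\lambda(E/\lambda)^s.
\]
This proves the first estimate. Over $K$, the density of $\e$ is $\frac12|Df|^2+O(|Df|^4)$. As $s<2$ and $\lambda<1$,
\[
\int_K|Df|^4\le C\int_{C_1}g^s\,d\|T\|\le CE^s\le C\lambda(E/\lambda)^s.
\]
This proves the second estimate.
\end{proof}

We finish by checking that the exponents are optimal for $n\ge2$ and $Q\ge2$. For small $t>0$, consider the product of $\R^{m-2}$ with the complex curve $\{(z,w)\in\mathbb C^2:w^Q=tz\}$, with $w$ vertical. This current is area-minimizing and has degree $Q$. Its slope is comparable to $t^{1/Q}|z|^{1/Q-1}$, and its excess $E$ is comparable to $t^{2/Q}$. For $p=\frac{2Q}{Q-1}$,
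\[
\int_{C_2}|\vec T-\vec e\,|^p\,d\|T\|\ge cE^{p/2}\int_{t^{1/(Q-1)}}^1\frac{dr}r\ge cE^{p/2}\log\frac1t,
\]
so Theorem \ref{thm:Lp} fails at the endpoint. For fixed $\lambda$, the slope exceeds $C\sqrt\lambda$ over a set of measure at least $cE^{Q/(Q-1)}$. So Theorem \ref{thm:approx} fails for $s>\frac Q{Q-1}$.

\end{document}
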